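\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\Rev}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[Horseshoes in the H\'enon--Heiles system]{Horseshoes on every energy level above the escape energy of the H\'enon--Heiles system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the H\'enon--Heiles Hamiltonian above its escape energy $\frac16$. We prove that on every energy level $h>\frac16$, each of the three Lyapunov orbits has infinitely many transverse homoclinic orbits. It follows that each of these levels contains a horseshoe, carries no nonconstant real-analytic first integral, and exhibits fractal scattering. The proof is not perturbative and is not computer assisted. An area argument, reversibility and the twist near the Lyapunov orbit reduce the problem to an estimate along a single trajectory through the origin. We prove this estimate for all energies by following the energy of the motion transverse to an axis of symmetry.
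\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The system introduced by H\'enon and Heiles \cite{HH64} is the standard example of chaos in a Hamiltonian flow with two degrees of freedom. Above the energy $\frac16$ its potential well opens in three directions, and it becomes a standard example of chaotic scattering as well. Numerical experiments find irregular motion and fractal exit basins throughout the range that has been explored, see for instance \cite{AVS01}. The known proofs cover only part of this range. This paper is about the following question:
\medskip

\emph{Is the H\'enon--Heiles flow chaotic on every energy level above the escape energy?}

\medskip
We show that it is. Every such level contains transverse homoclinic orbits, and hence a horseshoe.

The Hamiltonian is
\begin{equation}\label{eq: H}
 H(x,y,p,v)=\frac12(p^2+v^2)+\frac12(x^2+y^2)+x^2y-\frac13y^3,
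\end{equation}
where $p$ and $v$ are the momenta conjugate to $x$ and $y$. The potential is invariant under the rotation of the plane by $\frac{2\pi}3$. Its critical points are a minimum at the origin, with value $0$, and three saddles at $(0,1)$ and $(\pm\frac{\sqrt3}2,-\frac12)$, with value $\frac16$. The flow is reversed by the involution
\[
 \Rev(x,y,p,v)=(x,y,-p,-v).
\]

The rigorous study of the levels $h>\frac16$ was begun by Churchill, Pecelli and Rod. They found a hyperbolic periodic orbit in each of the three necks \cite{CPR75,RPC77}, and Churchill and Rod \cite{CR80} obtained horseshoes from nondegenerate connections between such orbits. This construction starts from an orbit that crosses the well from one neck to another. Such crossing orbits are available at high energy. As far as we know, their existence on the remaining levels rests on numerical evidence. We refer to the survey \cite{CPR79} for this program.

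A second group of results concerns energies close to $\frac16$. On the critical level, each saddle-center has a homoclinic loop. The dynamics near such loops was studied by Lerman \cite{Lerman91} and by Mielke, Holmes and O'Reilly \cite{MHO92}. Grotta Ragazzo \cite{Ragazzo94} and Yagasaki \cite{Yagasaki00} used the variational equation along the loop to obtain horseshoes in the H\'enon--Heiles system near the critical level. Arioli and Zgliczy\'nski \cite{AZ01,AZ03} gave computer assisted proofs of symbolic dynamics on the critical level and in an explicit interval around it. For energies slightly above $\frac16$, de Paulo, Kim, Salom\~ao and Schneider \cite{dPKSS} constructed transverse foliations, which force homoclinic or heteroclinic orbits. Complex-analytic nonintegrability is known by Ziglin's method \cite{Ziglin82,Ito85}, but it does not by itself produce chaos on a given real level.

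The difficulty at intermediate energies is that no small parameter is available and the periodic orbits in the necks are not explicit. Preservation of area readily gives intersections between their stable and unstable manifolds. However, it leaves open the possibility that these manifolds coincide, as they do in an integrable system. We exclude this possibility at every energy.

\subsection{The necks and the Lyapunov orbits}
For $h>\frac16$, let $\M_h=H^{-1}(h)$. This is a connected, noncompact, regular energy level. Put
\[
 y_1=y,\qquad y_2=\tfrac12(\sqrt3\,x-y),\qquad y_3=\tfrac12(-\sqrt3\,x-y).
\]
These functions are permuted by the rotation. We call $\M_h\cap\{y_j\geq1\}$ the $j$-th \emph{neck}. It contains exactly one orbit that is bounded in both time directions. This orbit $P_j$ is periodic and hyperbolic, and we call it the \emph{Lyapunov orbit} of the neck. These are the orbits of \cite{CPR75,RPC77}. We need some additional information about their invariant manifolds, so we include a short proof in Section~\ref{sec: neck}.

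The orbits that come from infinity through the first neck cross $\{y=1\}$ for the first time in an open disk $T^-$. The orbits that go to infinity through this neck cross $\{y=1\}$ for the last time in the disk $T^+=\Rev(T^-)$. The boundaries of $T^-$ and $T^+$ lie in the unstable and stable manifolds of $P_1$, respectively.

\subsection{Transverse homoclinic orbits above the escape energy}
Our main result is the following.

\begin{thm}\label{thm: main}
For every $h>\frac16$ and every $j\in\{1,2,3\}$, the Lyapunov orbit $P_j$ has infinitely many geometrically distinct homoclinic orbits along which $W^u(P_j)$ and $W^s(P_j)$ intersect transversely in $\M_h$.
\end{thm}

There are no exceptional energies and no genericity assumptions. The usual consequences therefore hold on each level separately.

\begin{thm}\label{thm: consequences}
For every $h>\frac16$, the following statements hold.
\begin{enumerate}
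\item[(i)] The level $\M_h$ contains a compact hyperbolic invariant set with positive topological entropy. The number of periodic orbits in $\M_h$ with period at most $T$ grows at least exponentially in $T$.
\item[(ii)] Every real-analytic function on $\M_h$ that is invariant under the flow is constant.
\item[(iii)] There is a segment in the incoming disk $T^-$ on which the points with bounded forward orbit form a set of positive Hausdorff dimension.
\end{enumerate}
\end{thm}

Our homoclinic orbits do not have to visit a second neck. In particular, we do not prove that crossing orbits exist for all $h>\frac16$. We also make no claim for $h\leq\frac16$.

\subsection{Idea of the proof}
There are three steps. First, we describe the neck at arbitrary energy. If the phase of the oscillation across the neck is used as time, the motion along the neck is governed by a Hamiltonian that is convex in the position and concave in the momentum. This gives the Lyapunov orbit and the disks $T^\pm$.

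Next, we prove a criterion for transverse homoclinic orbits. The orbit on the $y$-axis enters through $T^-$, turns around once, and leaves through $T^+$. Suppose that some other orbit entering through $T^-$ does not behave in this way. Since $T^-$ and $T^+$ have equal areas, an arc of the unstable manifold must then reach the stable manifold from outside $T^+$. This arc is twisted during its next passage near $P_1$, and it meets its own image under $\Rev$ transversely infinitely many times. Area arguments of this type go back to Conley and McGehee \cite{Conley68,McGehee69}. The last part of the argument is due to Liu and Salom\~ao \cite[Lemma~6.3]{LS26}, who proved it for small Lyapunov orbits of the restricted three-body problem.

Finally, we exhibit an orbit that satisfies the criterion. It passes through the origin, and its initial conditions are explicit. The energy of its motion in the $x$-direction is a monotone function of $y$ on each leg of the trajectory. In the past this energy is small enough for the orbit to have come from infinity. During the turn at the wall opposite the neck it is amplified, so that the orbit cannot leave at its first return. This estimate is the main new ingredient.

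\section{The dynamics in a neck}\label{sec: neck}
Throughout the paper, we fix $h=\frac16+\delta$ with $\delta>0$. By symmetry, it is enough to consider the first neck, and we write $P=P_1$.

\subsection{The transverse energy}
Put
\[
 k(y)=1+2y,\qquad W(y)=\frac16(1-y)^2(1+2y),\qquad
 E=\frac12\big(p^2+k(y)x^2\big).
\]
Note that $W'(y)=y^2-y$, and that $W\geq0$ exactly when $y\geq-\frac12$. Hamilton's equations are
\begin{equation}\label{eq: motion}
 \dot x=p,\qquad \dot p=-k(y)x,\qquad \dot y=v,\qquad \dot v=W'(y)-x^2,
\end{equation}
and the equation $H=h$ reads
\begin{equation}\label{eq: energy}
 \frac12v^2+E=\delta+W(y).
\end{equation}
We call $E$ the \emph{transverse energy}. It satisfies
\begin{equation}\label{eq: E-dot}
 \dot E=x^2v,\qquad
 \frac{d}{dt}\Big(\frac{2E}{k}\Big)=-\frac{2p^2v}{k^2}\quad\text{where }k\neq0.
\end{equation}
Thus $dE/dy=x^2\geq0$ on every arc where $v\neq0$. For $y>-\frac12$, the quantity $2E/k$ is an upper bound for $x^2$, and it does not increase while $v\geq0$.

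We say that an orbit \emph{escapes} if at some time it satisfies
\begin{equation}\label{eq: escape}
 y\geq1,\qquad v\geq0,\qquad \frac{2E}{k(y)}<W'(y).
\end{equation}

\begin{lem}\label{lem: escape}
Once \eqref{eq: escape} holds, it continues to hold, $\dot v$ is positive, and $y\to+\infty$. Moreover, \eqref{eq: escape} holds at each of the following points of $\M_h$:
\begin{enumerate}
\item[(a)] the points with $y>1$ and $v\geq\sqrt{2\delta}$;
\item[(b)] the points with $y\geq Y:=2+\delta$ and $v\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
While $v\geq0$, the quantity $2E/k$ does not increase and $W'(y)$ does not decrease. Hence $\dot v\geq W'(y)-2E/k$ stays above a positive constant. If $y$ were bounded, the orbit would stay in a compact set, and this is incompatible with the lower bound for $\dot v$.

In case (a), \eqref{eq: energy} gives $E\leq W(y)$, so $2E/k\leq\frac13(y-1)^2<W'(y)$. In case (b), we have $2E/k\leq\frac25\delta+\frac13(y-1)^2$, whereas $W'(y)-\frac13(y-1)^2=\frac13(y-1)k\geq\frac53(1+\delta)$.
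\end{proof}

Shortly after \eqref{eq: escape} holds, all three inequalities are strict. Hence escape is an open condition on the initial point. We also record that
\begin{equation}\label{eq: strict-max}
 \text{if $y=1$ and $v=0$, then $y(t)$ has a strict local maximum.}
\end{equation}
Indeed, at such a point $E=\delta>0$ and $\dot v=-x^2$. If $x=0$, then $\dot v=\ddot v=0$ and $\dddot v=-2p^2<0$.

\subsection{A monotone quadratic form}
The plane $\{x=p=0\}$ is invariant. Outside this plane, write $x=\rho\sin\varphi$ and $p=\rho\cos\varphi$. In the neck,
\[
 \dot\varphi=D:=1+2y\sin^2\varphi\geq1,\qquad \rho^2=\frac{2E}{D}.
\]
We use $\varphi$ as time and eliminate $E$ by \eqref{eq: energy}. Then \eqref{eq: motion} becomes the $\pi$-periodic, real-analytic Hamiltonian system
\begin{equation}\label{eq: reduced}
 \frac{dy}{d\varphi}=-K_v,\qquad \frac{dv}{d\varphi}=K_y,\qquad
 K(y,v,\varphi)=\frac{\delta+W(y)-\frac12v^2}{1+2y\sin^2\varphi}.
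\end{equation}
Consider the rectangle $\B=[1,Y]\times[-\sqrt{2\delta},\sqrt{2\delta}]$. The numerator $E$ of $K$ is nonnegative on $\B$.

\begin{lem}\label{lem: cone}
Let $(\Delta y,\Delta v)$ be the difference of two solutions of \eqref{eq: reduced} in $\B$, or a solution of the linearized equation along a solution in $\B$. Then $Q=\Delta y\,\Delta v$ satisfies
\begin{equation}\label{eq: cone}
 \frac{dQ}{d\varphi}\geq\frac{\Delta y^2+\Delta v^2}{1+2Y}\geq\frac{2|Q|}{1+2Y}.
\end{equation}
\end{lem}

\begin{proof}
We have $K_{vv}=-1/D$. Since $0\leq D_y/D\leq2/k$, and since $E\geq0$ and $W'\geq0$ on $\B$,
\[
 DK_{yy}=W''-2W'\frac{D_y}{D}+2E\frac{D_y^2}{D^2}
 \geq2y-1-\frac{4y(y-1)}{1+2y}=\frac{4y-1}{1+2y}\geq1.
\]
In the derivative of $Q$ the mixed partial derivatives cancel, and we obtain $\overline{K}_{yy}\Delta y^2-\overline{K}_{vv}\Delta v^2$. The bar denotes the average over the segment joining the two solutions, which lies in $\B$. In the linearized case it denotes the value on the given solution. Finally, $D\leq1+2Y$.
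\end{proof}

It follows that a nonzero $(\Delta y,\Delta v)$ that stays bounded for all future times must have $Q<0$ at all times. Otherwise $Q$ would become positive and grow exponentially.

\subsection{The Lyapunov orbit and the disks \texorpdfstring{$T^\pm$}{T+ and T-}}
Let $S^\pm=\M_h\cap\{y=1,\ \pm v>0\}$. The coordinates $(x,p)$ identify each of these sections with the open ellipse $\{p^2+3x^2<2\delta\}$. On $S^+$, the ray with angle $\varphi$ is parametrized by $v\in(0,\sqrt{2\delta}]$, and $v=\sqrt{2\delta}$ corresponds to the center.

\begin{prop}\label{prop: neck}
The neck contains a unique orbit $P$ that is bounded in both time directions. It is periodic, $\Rev$-invariant and hyperbolic, with positive multipliers. There is a real-analytic function $v_s:\R/2\pi\Z\to(0,\sqrt{2\delta})$ such that the forward orbit of a point of $S^+$
\begin{enumerate}
\item[(i)] escapes without leaving $\{y\geq1\}$, if $v>v_s(\varphi)$;
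\item[(ii)] stays in the interior of $\B$ for $t>0$ and converges to $P$, if $v=v_s(\varphi)$;
\item[(iii)] enters $\{y<1\}$, if $v<v_s(\varphi)$.
\end{enumerate}
In case {\rm(ii)}, the orbit has a smaller value of $y$ than $P$ at each value of $\varphi$.
\end{prop}

\begin{proof}
Suppose that an orbit starts on $\{y=1,\ v\geq0\}$, stays in $\{y\geq1\}$ and does not escape. We call it \emph{trapped}. It has $y>1$ for $t>0$ by \eqref{eq: strict-max}, and it has $y<Y$ and $v<\sqrt{2\delta}$ by Lemma~\ref{lem: escape}. It also has $v>-\sqrt{2\delta}$. Otherwise Lemma~\ref{lem: escape}(a), applied in backward time, would give $y>1$ at $t=0$. Thus a trapped orbit lies in the interior of $\B$ for $t>0$.

Fix $\varphi$ and consider the initial conditions $y=1$, $v\in[0,\sqrt{2\delta}]$. Those whose orbit enters $\{y<1\}$ form an open set, which contains $v=0$ by \eqref{eq: strict-max}. Those whose orbit escapes without leaving $\{y\geq1\}$ form a disjoint open set, which contains $v=\sqrt{2\delta}$. Hence some $v_s(\varphi)$ gives a trapped orbit. It is unique, because two trapped orbits would have $Q=0$ initially. Statements (i) and (iii) follow by connectedness.

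Translating a trapped solution by multiples of $\pi$ and passing to a limit, we obtain a solution of \eqref{eq: reduced} that stays in $\B$ for all $\varphi\in\R$. There is only one such solution. Indeed, for two of them, \eqref{eq: cone} forces $Q\equiv0$, and then their difference vanishes. The solution is therefore $\pi$-periodic. It has $E>0$, since $E$ vanishes on $\B$ only at the points $(1,\pm\sqrt{2\delta})$, where $dy/d\varphi\neq0$. So it defines a periodic orbit $P$ of \eqref{eq: motion}, which closes when $\varphi$ increases by $2\pi$. By \eqref{eq: strict-max} and Lemma~\ref{lem: escape}, every orbit in the neck that is bounded in both time directions lies in the interior of $\B$. Hence $P$ is the only one, and in particular $\Rev(P)=P$.

By \eqref{eq: cone}, the monodromy matrix of $P$ in the coordinates $(y,v)$ maps every nonzero vector of the closed positive quadrant into the open quadrant. Its entries are thus positive, and its determinant is $1$. Hence its eigenvalues are positive and different from $1$. The unstable direction has $Q>0$ and the stable direction has $Q<0$.

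Now compare a trapped solution with $P$. Here $Q$ is negative and increasing, so \eqref{eq: cone} shows that $\Delta y^2+\Delta v^2$ is integrable. Its derivative is bounded, and hence it tends to zero. This proves (ii). Since $Q\neq0$, the sign of $\Delta y$ is constant, and it is initially negative.

It remains to prove that $v_s$ is analytic. Near the initial point of a trapped orbit, the corresponding sheet of $W^s(P)$ is an analytic surface that meets each plane $\{\varphi=\mathrm{const}\}$ in a curve. A tangent vector to this curve tends to zero under the linearized flow. It therefore has $Q<0$, and its $y$-component is nonzero. By the implicit function theorem, the sheet meets $\{y=1\}$ in an analytic graph over $\varphi$. The orbits through this graph stay close to the given one for all $t\geq0$, so they are trapped. Thus the graph is that of $v_s$.
\end{proof}

We define
\[
 T^+=\{v>v_s(\varphi)\}\subset S^+,\qquad T^-=\Rev(T^+)\subset S^-,
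\]
where the center is included in $T^+$. These are open disks with compact closures in $S^\pm$, and they have the same area with respect to $dx\wedge dp$. Their boundaries are analytic closed curves
\[
 C^s=\partial T^+\subset W^s(P),\qquad C^u=\partial T^-\subset W^u(P).
\]

\section{A criterion for transverse homoclinic orbits}\label{sec: criterion}

\subsection{Reversibility and the twist near the Lyapunov orbit}
The next lemma is a version of \cite[Lemma~6.3]{LS26}. Since our Lyapunov orbit need not be small, we replace the normal form at the saddle-center by Moser's normal form for the return map \cite{Moser56}. The latter states that a real-analytic area-preserving map, near a hyperbolic fixed point with positive eigenvalues, takes the form
\begin{equation}\label{eq: Moser}
 F(\xi,\eta)=\big(\xi e^{\lambda(\xi\eta)},\,\eta e^{-\lambda(\xi\eta)}\big),\qquad \lambda(0)>0,
\end{equation}
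in suitable real-analytic coordinates, with $\lambda$ real analytic.

\begin{lem}\label{lem: twist}
Let $\gamma:[0,\epsilon)\to S^+$ be a real-analytic arc contained in $W^u(P)$. Assume that $\gamma(0)\in C^s$ and that $\gamma(s)\notin\overline{T^+}$ for $s>0$. Then $P$ has infinitely many geometrically distinct transverse homoclinic orbits.
\end{lem}

\begin{proof}
Let $\Sigma=\{p=0,\ x>0\}$ be the section $\varphi=\frac\pi2$ near $P$, with coordinates $(y,v)$, and let $F$ be its return map. The involution $\Rev$ preserves $\Sigma$ and acts on it by $(y,v)\mapsto(y,-v)$. The local stable curve of $F$ is a decreasing graph over $y$, and the local unstable curve is an increasing graph. We call a branch of these curves \emph{inner} if it lies on the side of smaller $y$. Choose coordinates \eqref{eq: Moser} on a small square so that the inner branches are the positive half-axes. Near the fixed point, $\Rev$ exchanges these half-axes and preserves the quadrant $\{\xi>0,\ \eta>0\}$ between them.

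Shorten $\gamma$ and follow it forward to an analytic arc $\gamma_1\subset\Sigma$ close to $P$. By Proposition~\ref{prop: neck}, the point $\gamma_1(0)$ lies on the positive $\eta$-axis. For $s>0$, compare the orbit of $\gamma(s)$ with the trapped orbit that starts at the same angle $\varphi$. Initially $\Delta y=0$ and $\Delta v<0$. For small $s$ both orbits remain in $\B$ until they reach the square, so Lemma~\ref{lem: cone} gives $\Delta y<0$ and $\Delta v<0$ there. Hence $\gamma_1(s)$ lies below the local stable curve, on the same side as the inner unstable branch. In other words, $\xi>0$ at $\gamma_1(s)$.

The function $I=\xi\eta$ is analytic along $\gamma_1$, vanishes at $s=0$ and is positive for $s>0$. After shortening the arc again, we may use $I$ as a parameter. Then $\gamma_1$ is given by $\eta=f(I)$, where $f(0)>0$ and $If'(I)\to0$ as $I\downarrow0$. In the same way, the arc $\gamma_2=\Rev(\gamma_1)\subset W^s(P)$ is given by $\xi=g(I)$, where $g(0)>0$ and $Ig'(I)\to0$.

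The map $F$ preserves $I$. Hence the point of $\gamma_1$ with parameter $I$ is sent to $\gamma_2$ by $F^n$ if
\[
 \Phi_n(I):=\log I+n\lambda(I)-\log\big(f(I)g(I)\big)=0.
\]
The intermediate iterates then stay in the square, since $\xi$ and $\eta$ are monotone along the orbit. Consider the interval $0<I\leq e^{-n\lambda(0)/2}$. For large $n$, the function $\Phi_n$ tends to $-\infty$ at the left end and is positive at the right end. Moreover, $I\Phi_n'(I)\to1$ uniformly on this interval as $n\to\infty$. Thus $\Phi_n$ has a simple zero $I_n$. In the coordinates $(I,\log\xi)$, the curves $F^n(\gamma_1)$ and $\gamma_2$ are graphs whose difference is $\Phi_n$. They therefore cross transversely at $I_n$.

The homoclinic points of $\gamma_1$ with parameters $I_n$ converge to $\gamma_1(0)\notin P$. A single homoclinic orbit meets a compact part of $\Sigma\setminus P$ only finitely many times. Hence these points belong to infinitely many different orbits.
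\end{proof}

\subsection{Simple passages through the well}

\begin{defi}
A point $z\in S^-$ is \emph{simple} if there are times $0<t_0<t_1$ such that its orbit satisfies
\[
 v<0\ \text{ on }[0,t_0),\qquad \dot v(t_0)>0,\qquad
 v>0\ \text{ on }(t_0,t_1],\qquad y(t_1)=1.
\]
We then write $G(z)\in S^+$ for the point reached at time $t_1$.
\end{defi}

The simple points form an open set. On this set, $G$ is injective and real analytic, and it preserves $dx\wedge dp$. We are interested in the orbits that come in through the closure of $T^-$, turn around once, and go out through the closure of $T^+$. Define
\[
 \U=\big\{z\in\overline{T^-}:\ z\text{ is simple and }G(z)\in\overline{T^+}\big\}.
\]
The center of $T^-$ belongs to $\U$, since it lies on the orbit with $x=p=0$.

Let $\delta_1<\delta$ be the maximum of $E$ on $\overline{T^\pm}$. By \eqref{eq: E-dot} and \eqref{eq: energy}, the passage of any $z\in\U$ satisfies
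\begin{equation}\label{eq: passage}
 E\leq\delta_1<\delta,\qquad v^2\geq2(\delta-\delta_1)+2W(y)
 \qquad\text{on }[0,t_1].
\end{equation}
In particular, the turning point lies in $\{y<-\frac12\}$.

\begin{lem}\label{lem: compact}
The set $\U$ is compact.
\end{lem}

\begin{proof}
By Lemma~\ref{lem: escape}(b) and symmetry, none of the functions $y_j$ has a local maximum with value at least $Y$ along an orbit. The endpoints of the passages lie in the compact set $\overline{T^-}\cup\overline{T^+}$. Hence $y_1,y_2,y_3$ are uniformly bounded from above along the passages. These bounds confine $(x,y)$ to a fixed triangle, so all the passages lie in a fixed compact subset of $\M_h$.

Let $z_n\in\U$ converge to $z$. We claim that the times $t_1(z_n)$ are bounded. Otherwise, the descending or the ascending parts would converge to a bounded half-orbit on which $y$ is monotone. On its limit set, $y$ would be constant. Then $v\equiv0$ and $x^2\equiv W'(y)$, so that $p\equiv0$. This would be an equilibrium, but $\M_h$ contains none.

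After passing to a subsequence, we obtain times $t_0\leq t_1$ such that the orbit of $z$ has $v\leq0$ on $[0,t_0]$ and $v\geq0$ on $[t_0,t_1]$. It reaches $\overline{T^+}$ at time $t_1$ and satisfies \eqref{eq: passage}. To prove that $z$ is simple, it is enough to show that $v$ has no multiple zero in $[0,t_1]$.

Suppose that $v(\tau)=\dot v(\tau)=0$. By \eqref{eq: passage} we have $y(\tau)<-\frac12$. Hence, at time $\tau$,
\[
 k<0,\qquad x^2=W'(y)>0,\qquad \ddot v=-2xp.
\]
If $p(\tau)=0$, then $\dddot v(\tau)=2kx^2<0$. Thus $v$ changes sign from positive to negative, which is impossible. If $p(\tau)\neq0$, then $v$ does not change sign at $\tau$, and so $\tau\neq t_0$. Reversing time if necessary, we may assume that $\tau<t_0$. Then $\ddot v(\tau)<0$, that is, $xp>0$ at time $\tau$.

Let $\tau'>t_0$ be the time at which $y(\tau')=y(\tau)$. On $[\tau,\tau']$ we have $k<0$, and therefore $\frac{d}{dt}(xp)=p^2-kx^2\geq0$. So $x^2$ is strictly increasing on this interval. Since $v$ has integral zero over $[\tau,\tau']$,
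\[
 E(\tau')-E(\tau)=\int_\tau^{\tau'}\big(x(t)^2-x(t_0)^2\big)v(t)\,dt>0.
\]
Now \eqref{eq: energy} gives $v(\tau')^2<v(\tau)^2=0$, a contradiction.
\end{proof}

\subsection{The area argument}

\begin{prop}\label{prop: criterion}
If $T^-$ is not contained in $\U$, then $P$ has infinitely many geometrically distinct transverse homoclinic orbits.
\end{prop}

\begin{proof}
We first show that $\U\cap C^u$ is neither empty nor all of $C^u$.

Suppose that it is empty. Then $\U$ is a compact subset of the open disk $T^-$. Since $G$ is a local diffeomorphism, $G(\U)$ is open in $\overline{T^+}$. It is also compact and nonempty, so $G(\U)=\overline{T^+}$. Hence $\U$ has the same area as $T^+$, and therefore the same area as $T^-$. This is impossible for a compact subset of $T^-$.

Suppose that $C^u\subset\U$. Then $G(C^u)$ is a simple closed curve in $\overline{T^+}$. Apply Stokes' theorem to the form $p\,dx+v\,dy$ on the cylinder of orbits from $C^u$ to $G(C^u)$. It shows that $G(C^u)$ encloses the same area as $C^u$, which is the area of $T^+$. Hence $G(C^u)=C^s$. By injectivity, $G$ maps $\U\cap T^-$ into the open disk $T^+$. Thus $\U\cap T^-$ is open in $T^-$. It is also closed in $T^-$ and nonempty, so $T^-\subset\U$. This contradicts the hypothesis.

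Now let $z$ be a boundary point of the closed set $\U\cap C^u$ in the circle $C^u$. Then $z$ is simple, and there are points of $C^u$ arbitrarily close to $z$ whose images lie outside $\overline{T^+}$. Hence $G(z)\in C^s$. Along the image of $C^u$ near $z$, the function $v-v_s(\varphi)$ is real analytic. It vanishes at $G(z)$ and takes negative values arbitrarily close to this point. So it is negative on a one-sided neighborhood of $G(z)$ in the curve. This is an arc as in Lemma~\ref{lem: twist}.
\end{proof}

\section{Estimates for an orbit through the origin}\label{sec: orbit}
We now verify the hypothesis of Proposition~\ref{prop: criterion}. Set
\begin{equation}\label{eq: kappa}
 \kappa=\begin{cases}\frac9{10},&0<\delta\leq\frac25,\\[2pt]
 \frac12,&\delta>\frac25,\end{cases}
 \qquad p_0=\sqrt{\kappa\delta}.
\end{equation}
Let $\Gamma\subset\M_h$ be the orbit with initial conditions
\[
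 x(0)=y(0)=0,\qquad p(0)=p_0,\qquad v(0)=-\sqrt{2h-p_0^2}.
\]
At the origin its transverse energy is $\frac12\kappa\delta$.

\subsection{The past of the orbit}

\begin{lem}\label{lem: past}
The orbit $\Gamma$ has $v<0$ for all $t\leq0$ in its interval of existence, and it crosses $S^-$ in the past at a point $z_*\in T^-$.
\end{lem}

\begin{proof}
We consider the reversed orbit, which leaves the origin with $|p|=p_0$ and $v>0$. We show that $v$ stays above a positive constant. Then $y\to+\infty$ and $2E/k$ is bounded, so this orbit escapes. By Proposition~\ref{prop: neck}, it crosses $S^+$ in $T^+$.

As long as $v>0$, we have
\begin{equation}\label{eq: past-bounds}
 \frac{2E}{k}\leq p_0^2,\qquad |x(t)|\leq p_0t.
\end{equation}
The first inequality follows from \eqref{eq: E-dot}. The second holds up to the first zero $t'$ of $p$, because $|p|$ decreases on $[0,t']$. After that time, $x^2\leq2E/k\leq x(t')^2$.

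Assume first that $\delta\leq2$. For $0\leq y\leq\frac13$, we obtain $E\leq\frac56p_0^2<\delta$ from \eqref{eq: past-bounds}. Hence $v^2>2W(\frac13)=\frac{20}{81}$, and $t^2\leq\frac{81}{20}y^2$. When $y=\frac13$, this gives
\[
 2E=p_0^2+2\int_0^{1/3}x^2\,dy\leq\frac{11}{10}p_0^2,
 \qquad\text{so that}\qquad \frac{2E}{k}\leq\frac23p_0^2.
\]
The last bound persists while $v>0$. By convexity, $\frac1k\geq\frac13-\frac29(y-1)$. Thus, for $y\geq\frac13$, equation \eqref{eq: energy} yields
\[
 \frac{v^2}{2k}\geq\frac\delta k+\frac{(y-1)^2}{6}-\frac{\kappa\delta}3
 \geq\frac{(1-\kappa)\delta}{3}-\frac{2\delta}{9}(y-1)+\frac{(y-1)^2}6
 \geq\frac{\delta}{27}\big(9(1-\kappa)-2\delta\big).
\]
The right-hand side is positive in both cases of \eqref{eq: kappa}.

Assume now that $\delta>2$, so that $p_0^2=\frac12\delta$. Initially $v^2>\delta$. As long as $v^2\geq\delta$, we have $t\leq y/\sqrt\delta$, and \eqref{eq: past-bounds} gives $x^2\leq\frac12y^2$. Hence $E\leq\frac14\delta+\frac16y^3$, and
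\[
 \frac{v^2}2\geq\frac{3\delta}4+\frac16-\frac{y^2}2+\frac{y^3}6
 \geq\frac{3\delta}4-\frac12>\frac\delta2.
\]
Therefore $v^2>\delta$ at all later times.
\end{proof}

\subsection{The amplification at the wall}

\begin{prop}\label{prop: amplification}
The point $z_*$ does not belong to $\U$.
\end{prop}

\begin{proof}
Suppose that $z_*\in\U$. Then, after time $0$, the orbit $\Gamma$ descends to a turning point $y=-w<-\frac12$ and ascends to $y=1$. Let $t_-<t_+$ be the two times at which $y=-\frac12$. We normalize the transverse motion by
\[
 \zeta=\frac{x}{p_0},\qquad \EE=\dot\zeta^2+k\zeta^2=\frac{2E}{p_0^2}.
\]
Thus $\ddot\zeta=-k\zeta$, $\zeta(0)=0$, $\dot\zeta(0)=1$, and $d\EE/dy=2\zeta^2$ on both legs. By \eqref{eq: passage}, the whole passage satisfies
\begin{equation}\label{eq: assumed}
 \EE<\frac2\kappa,\qquad v^2>2W(y).
\end{equation}
We show that the first inequality is violated when the orbit returns to $y=\frac15$. The numerical values used below are collected in Appendix~\ref{app: constants}.

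\smallskip
\emph{Step 1: the descent.} We claim that
\begin{equation}\label{eq: m}
 \dot\zeta\geq m:=0.83\qquad\text{on }[0,t_+].
\end{equation}
For $-\frac12\leq y\leq0$, write $k(y)=3\tanh^2\frac\tau2$, where $0\leq\tau\leq\tau_0:=\log(2+\sqrt3)$. Then $dy/d\tau=\sqrt{2W(y)}$. By \eqref{eq: assumed}, on $[0,t_-]$ we have $dt\leq|d\tau|$ and $t\leq\tau_0-\tau$. As long as $\dot\zeta>0$, we also have $0\leq\zeta\leq t$. Hence
\[
 1-\dot\zeta(t)=\int_0^tk\zeta\,dt'
 \leq\int_0^{\tau_0}3\tanh^2\tfrac\tau2\,(\tau_0-\tau)\,d\tau<0.17.
\]
This proves \eqref{eq: m} on $[0,t_-]$. On $[t_-,t_+]$ we have $k\leq0$, so $\dot\zeta$ increases.

\smallskip
\emph{Step 2: the turn.} Put $u=-y$. On both legs, for $0\leq u\leq w$,
\[
 \frac{v^2}2=\int_u^w(s+s^2-x^2)\,ds
 \leq\frac{w^2-u^2}2+\frac{w^3-u^3}3\leq\frac{1+w}2(w^2-u^2).
\]
Write $u=w\sin\theta$, where $\theta$ increases from $0$ at the origin and equals $\frac\pi2$ at the turning point. The last inequality says that $\dot\theta\leq\sqrt{1+w}$. Together with \eqref{eq: m}, it shows that on $[0,t_+]$ we have $\zeta(0)=0$ and
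\begin{equation}\label{eq: zeta-theta}
 \frac{d\zeta}{d\theta}\geq\frac{m}{\sqrt{1+w}}.
\end{equation}
Set
\[
 A=\zeta(t_+),\qquad B=\dot\zeta(t_+),\qquad \beta=\arccos\frac1{2w}.
\]
Since $\theta(t_+)=\frac\pi2+\beta$, we obtain
\begin{equation}\label{eq: A}
 A^2\geq\frac{m^2}{1+w}\Big(\frac\pi2+\beta\Big)^2.
\end{equation}

A depth $u\in[\frac12,w]$ is attained at $\theta=\frac\pi2\mp\arccos\frac uw$. Let $\zeta_-(u)$ and $\zeta_+(u)$ be the corresponding values of $\zeta$. By \eqref{eq: zeta-theta},
\[
 \zeta_+-\zeta_-\geq\frac{2m}{\sqrt{1+w}}\arccos\frac uw,\qquad
 \zeta_++\zeta_-\geq\frac{\pi m}{\sqrt{1+w}}.
\]
At the times $t_\pm$ we have $\EE=\dot\zeta^2$. Since $\arccos$ is concave on $[0,1]$, it follows that
\begin{equation}\label{eq: B}
 B^2=\dot\zeta(t_-)^2+2\int_{1/2}^w(\zeta_+^2-\zeta_-^2)\,du
 \geq m^2\Big(1+\frac{2\pi\beta\,(w-\frac12)}{1+w}\Big).
\end{equation}

We claim that \eqref{eq: A} and \eqref{eq: B} imply
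\begin{equation}\label{eq: two-bounds}
 B^2+\frac75A^2>\frac2\kappa,\qquad 2B>1.09\sqrt{\frac2\kappa}.
\end{equation}
Suppose first that $w\geq\frac34$. Then $\beta>0.84$, and therefore
\[
 2\pi\beta\Big(w-\frac12\Big)+\frac75\Big(\frac\pi2+\beta\Big)^2
 \geq5.27\Big(w-\frac12\Big)+8.13\geq5.27\,(1+w).
\]
Hence $B^2+\frac75A^2\geq6.27\,m^2>4$. Moreover, $B^2\geq m^2(1+\frac{5.27}7)>1.09^2$. Since $2/\kappa\leq4$, this proves \eqref{eq: two-bounds}.

Suppose next that $w<\frac34$. At the turning point, $E\leq E(0)\leq\frac12\kappa\delta$, and \eqref{eq: energy} gives
\[
 \Big(1-\frac\kappa2\Big)\delta\leq-W(-w)<-W\Big(-\frac34\Big)=\frac{49}{192}<\frac3{10}.
\]
This excludes the second case of \eqref{eq: kappa}, so $2/\kappa=\frac{20}9$. We have $\beta<1$ and $w-\frac12=w(1-\cos\beta)\leq\beta$. Thus
\[
 \Big(\frac\pi2+\beta\Big)^2\geq\frac{\pi^2}4+\pi\Big(w-\frac12\Big)\geq\frac{\pi^2}6(1+w).
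\]
Hence $B^2+\frac75A^2\geq m^2(1+\frac{7\pi^2}{30})>\frac{20}9$, and $2B\geq2m>1.09\sqrt{20/9}$. This proves \eqref{eq: two-bounds} in all cases.

\smallskip
\emph{Step 3: the ascent.} Consider the part of the ascending leg with $-\frac12\leq y\leq\frac15$. By \eqref{eq: assumed}, it satisfies $k|\zeta|\leq\sqrt{2k/\kappa}$ and $v>(1-y)\sqrt{k/3}$. The total variation of $\dot\zeta$ on this part is therefore at most
\[
 \int k|\zeta|\,dt\leq\sqrt{\frac2\kappa}\int_{-1/2}^{1/5}\frac{\sqrt3\,dy}{1-y}
 =\sqrt{\frac2\kappa}\,\sqrt3\,\log\frac{15}8<2B,
\]
where the last inequality follows from \eqref{eq: two-bounds}. As long as $\zeta>0$, the derivative $\dot\zeta$ decreases from its initial value $B$. Hence $|\dot\zeta|\leq B$. Define
\[
 J=\frac{\EE-B^2}{k}=\zeta^2-\frac{B^2-\dot\zeta^2}{k}.
\]
Since $\EE(t_+)=B^2$ and $d\EE/dy=2\zeta^2$, we have $J\to A^2$ as $y\downarrow-\frac12$. Also,
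\[
 \frac{dJ}{dy}=\frac{2(B^2-\dot\zeta^2)}{k^2}\geq0.
\]
Thus $\zeta^2\geq J\geq A^2$ as long as $\zeta>0$. In particular, $\zeta$ remains positive up to $y=\frac15$, where $k=\frac75$. At this point
\[
 \EE=B^2+\frac75J\geq B^2+\frac75A^2>\frac2\kappa.
\]
This contradicts \eqref{eq: assumed}.
\end{proof}

\section{Proofs of the main results}\label{sec: proofs}

\subsection{Proof of Theorem~\ref{thm: main}}
Fix $h>\frac16$. Lemma~\ref{lem: past} gives a point $z_*\in T^-$, and Proposition~\ref{prop: amplification} shows that $z_*\notin\U$. By Proposition~\ref{prop: criterion}, the orbit $P_1$ has infinitely many geometrically distinct transverse homoclinic orbits. The rotation by $\frac{2\pi}3$ gives the same conclusion for $P_2$ and $P_3$. \qed

\subsection{Proof of Theorem~\ref{thm: consequences}}
By the Smale--Birkhoff theorem \cite{Smale67,KH95}, a hyperbolic periodic orbit with a transverse homoclinic orbit lies in a compact, locally maximal hyperbolic set $\Lambda$ on which the flow is the suspension of a transitive subshift of finite type with positive entropy. Applied to $P$, this proves (i).

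Let $f$ be an invariant real-analytic function on $\M_h$. By continuity, it takes a constant value $c$ on $W^u(P)$. In the chart \eqref{eq: Moser}, the set $W^u(P)$ contains an arc that crosses the $\eta$-axis transversely away from the origin. The forward iterates of this arc contain infinitely many distinct graphs over a fixed interval of the $\xi$-axis, and these graphs converge to the axis. Hence, on each nearby line $\{\xi=\mathrm{const}\}$, the zeros of $f-c$ accumulate. So $f=c$ on an open subset of the section, and by invariance on an open subset of $\M_h$. Since $\M_h$ is connected, $f$ is constant. This proves (ii).

For (iii), note that $\U\cap T^-$ is a nonempty proper closed subset of the disk $T^-$. Let $z\in T^-$ be one of its boundary points. Then $G(z)\in C^s$, so $z\in W^s(P)$. Choose a short segment in $T^-$ through $z$ that is transverse to the curve $G^{-1}(C^s)$. The flow carries it to an arc in $\Sigma$ that is transverse to the local stable curve of $P$. This arc crosses all nearby local stable curves of $\Lambda$. For a horseshoe on a surface, the stable holonomies are locally bi-Lipschitz and every nonempty open piece of an unstable Cantor set has positive Hausdorff dimension, see \cite[Chapter~4]{PT93}. Hence the crossing points form a set of positive Hausdorff dimension. Their forward orbits converge to $\Lambda$ and are bounded. \qed

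\appendix
\section{The constants in the amplification estimate}\label{app: constants}
In Step 1 of the proof of Proposition~\ref{prop: amplification}, we have $\tanh^2\frac{\tau_0}2=\frac13$ and $\cosh^2\frac{\tau_0}2=\frac32$. The function $\frac12\tau^2-4\log\cosh\frac\tau2$ vanishes to second order at $0$, and its second derivative is $\tanh^2\frac\tau2$. Therefore
\[
 \int_0^{\tau_0}3\tanh^2\tfrac\tau2\,(\tau_0-\tau)\,d\tau
 =\frac32\tau_0^2-6\log\frac32<0.17,
\]
because $\tau_0<1.317$ and $\log\frac32>0.4054$.

In Step 2, we use $m^2=0.6889$ and $\arccos\frac23>0.84$, together with
\begin{gather*}
 2\pi\cdot0.84>5.27,\qquad \frac75\Big(\frac\pi2+0.84\Big)^2>8.13,\qquad 6.27\,m^2>4.3,\\
 m^2\Big(1+\frac{5.27}7\Big)>1.2>1.09^2,\qquad
 m^2\Big(1+\frac{7\pi^2}{30}\Big)>2.27>\frac{20}9,\qquad
 1.09\sqrt{\frac{20}9}<1.63<2m.
\end{gather*}
In Step 3, we use $\log\frac{15}8<0.629$, which gives $\sqrt3\,\log\frac{15}8<1.09$.

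\end{document}
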